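\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{Notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbf{G}_{m}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\pr}{pr}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\title[The BSD formula and geometric genus zero]
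{The Weil-\'etale Birch and Swinnerton-Dyer formula and surfaces of geometric genus zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Weil-\'etale Birch and Swinnerton-Dyer formula, with no finiteness
hypothesis, for the Jacobian of a pointed curve over a global function field
whenever the Lie algebra of its N\'eron model has vanishing $H^{1}$.
For this we show that the second cohomology of a surface of geometric genus zero
is spanned by divisors in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a proper smooth geometrically connected curve over $\F_{q}$ with function
field $K$, and let $A$ be an abelian variety over $K$ with N\'eron model $\mathcal{A}$.
Kato and Trihan \cite{KT03}, completing work of Tate, Milne, Schneider and Bauer,
showed that the Birch and Swinnerton-Dyer conjecture holds for $A$ once one primary
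component of the Tate-Shafarevich group $\Sha(A)$ is finite.
Assuming $\Sha(A)$ finite, Geisser and Suzuki \cite[Thm.\ 1.1]{GS20} proved that the
Weil-\'etale cohomology $H_{W}^{\ast}(S, \mathcal{A})$ is finitely generated and computes
the leading coefficient of $L(A, s)$ at $s = 1$.
The extension to one-motives \cite{GS22} and the equivariant refinement \cite{BKK}
keep this assumption. It has been verified only in special situations, for example for
isotrivial $A$, in analytic rank zero, for elliptic curves of analytic rank one, and for
Jacobians of fibrations on K3 surfaces or on surfaces dominated by products of curves;
see \cite{Ulm14} for background.

We remove the assumption under a condition on the vector bundle $\Lie(\mathcal{A})$,
which already occurs in the formula. As in \cite{GS20}, let $e$ be the Frobenius class in
$H_{W}^{1}(\F_{q}, \Z)$ and $\chi(H_{W}^{\ast}(S, \mathcal{A}), e)$ the multiplicative Euler
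characteristic of the complex given by cup product with $e$.

\begin{Thm} \label{thm: main}
Let $A$ be the Jacobian of a smooth projective geometrically connected curve over $K$
with a rational point. Assume that $H^{1}(S, \Lie(\mathcal{A})) = 0$.
Then $\Sha(A)$ is finite, the groups $H_{W}^{\ast}(S, \mathcal{A})$ are finitely generated,
$L(A, s)$ vanishes at $s = 1$ to order $r = \operatorname{rank} A(K)$, and
\[
 \lim_{s \to 1} \frac{L(A, s)}{(s - 1)^{r}}
 = \chi(H_{W}^{\ast}(S, \mathcal{A}), e)^{-1}
 \cdot q^{\chi(S, \Lie(\mathcal{A}))} \cdot (\log q)^{r}.
\]
These conclusions also hold for every abelian variety over $K$ that becomes, over a finite
extension $K'$, an isogeny factor of a product of such Jacobians over $K'$.
\end{Thm}

There is no condition on the characteristic, the dimension, the reduction or the
analytic rank. The hypothesis says that a regular model of the curve has geometric
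genus zero, and the theorem comes from the following result on surfaces.

\begin{Thm} \label{thm: surfaces}
Let $X$ be a smooth projective connected surface over an algebraically closed field,
with $H^{2}(X, \Order_{X}) = 0$.
\begin{enumerate}
\item The Picard number $\rho$ of $X$ equals its second Betti number $b_{2}$.
\item If $X$ is minimal of general type, then
\[
 \Delta_{X} = o \times X + X \times o + \sum_{i = 1}^{\rho} D_{i} \times D_{i}^{\vee}
 \quad \text{in } \CH^{2}(X \times X) \otimes \Q,
\]
where $o$ is a closed point and $(D_{i})$, $(D_{i}^{\vee})$ are dual bases of $\Pic(X) \otimes \Q$.
\end{enumerate}
\end{Thm}

In characteristic zero, (1) is the Lefschetz theorem on $(1,1)$-classes. In positive
characteristic it was known for surfaces that lift to characteristic zero and, by
classification, for those not of general type. To our knowledge the general case was open.
Assertion (2) is Bloch's conjecture for these surfaces. Over $\C$, that conjecture was
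proved for surfaces not of general type in \cite{BKL76} and for many families of general
type (see \cite{Voi14}), and a general proof has been announced by Guletski\u{\i} \cite{Gul}.
We also recall, but have not been able to check, a 2026 announcement by OpenAI of a proof
over $\C$ using virtual localization. That recollection prompted our approach, and we
claim no priority over $\C$.

The proof uses rank two sheaves with a section. We vary the stability condition as in
Thaddeus \cite{Tha94} and Mochizuki \cite{Moc09}, and derive a form of Mochizuki's formula
with values in the Chow groups of a power of $X$, in any characteristic.
That a dimension count in this formula yields nontrivial sum rules was observed by
G\"ottsche, Nakajima and Yoshioka \cite{GNY11}.
Let $\pi$ be the difference of the two sides in (2). After inserting many copies of $\pi$,
only two kinds of walls survive. One is a Hilbert scheme of points, whose contribution is
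given by Lehn's formula. The others come from effective divisors numerically equivalent to
the canonical class. All contribute the same symmetric power of $\pi$ with the same sign,
and their sum is zero. This forces $\pi = 0$.

In the last section we also obtain finite generation in all weights:

\begin{Thm} \label{thm: weights}
Let $X$ be a smooth projective geometrically connected surface over $\F_{q}$, geometrically
minimal of general type, with $H^{2}(X, \Order_{X}) = 0$. Then $H_{W}^{i}(X, \Z(n))$ is
finitely generated for all $i$ and $n$, and the special value formula
\cite[Thm.\ 1.3]{Gei04} for $\zeta(X, s)$ holds at every integer.
\end{Thm}

We do not prove finiteness of $\Sha(A)$ for all $A$.
The vanishing of $H^{2}(X, \Order_{X})$ is essential to the argument.

\begin{Notation}
In \S\S \ref{sec: virtual}--\ref{sec: diagonal} we work over an algebraically closed field $k$,
and Chow groups have rational coefficients. We fix a smooth projective connected surface $X$ with
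\[
 H^{1}(X, \Order_{X}) = H^{2}(X, \Order_{X}) = 0, \qquad
 K_{X} \text{ nef}, \qquad \kappa := K_{X}^{2} > 0,
\]
and an ample divisor $H$. Line bundles are often written additively. Put
\[
 \pi = \Delta_{X} - o \times X - X \times o - \sum_{i} D_{i} \times D_{i}^{\vee}.
\]
This is a symmetric idempotent correspondence. It kills $[X]$ and all divisor classes, and
$\deg(\pi \cdot \Delta_{X}) = b_{2} - \rho \ge 0$. For $l \ge 1$, define
\[
 \Pi_{l} = \sum_{\mathcal{P}} \prod_{\{u, v\} \in \mathcal{P}} \pr_{uv}^{\ast} \pi
 \in \CH_{2l}(X^{2l}),
\]
where $\mathcal{P}$ runs through the partitions of $\{1, \dots, 2l\}$ into pairs.

We fix an even integer $a \ge 6$, to be taken large in Prop.\ \ref{prop: dimension}, and set
\begin{equation} \label{eq: numbers}
 L = a K_{X}, \quad j = (a - 1) \kappa, \quad
 m = 3 + \tfrac{1}{2} (a - 2)(a - 3) \kappa, \quad n = m + j.
\end{equation}
If $E$ is a sheaf of rank two with determinant $L$ and $\deg c_{2}(E) = n$,
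then Riemann-Roch gives
\begin{equation} \label{eq: RR}
\begin{gathered}
 \chi(E) = (a - 2) \kappa - 1, \qquad \chi(E) - \chi(E, E) = 2m + 1, \\
 \chi(K_{X} + L) = n + 2j - 2.
\end{gathered}
\end{equation}
In particular $\chi(E)$ is odd.
\end{Notation}

\section{Review of virtual classes}
\label{sec: virtual}

A quasi-smooth derived algebraic space $V$ of finite type over $k$ has a virtual class
$[V]^{\vir}$, of dimension the rank of its tangent complex $T_{V}$. We use two facts about it.

The first is virtual localization. It is due to Graber and Pandharipande \cite{GP99} and is
proved over any field, with no embedding or resolution hypothesis, in \cite{AKLPR}.
Let $\Gm$ act on a proper $V$, and let $t$ be the first Chern class of the standard character.
On a component $F$ of the fixed locus, the weight zero part of $T_{V}$ defines a virtual class
$[F]^{\vir}$. If $N_{F}$ denotes the remaining part and $\eu$ the equivariant Euler class, then
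\begin{equation} \label{eq: localization}
 [V]^{\vir} = \sum_{F} \frac{[F]^{\vir}}{\eu(N_{F})}
 \quad \text{in } \CH_{\ast}^{\Gm}(V)[t^{-1}].
\end{equation}

The second is Siebert's formula \cite{Sie04}: the virtual class of a projective scheme
depends only on the scheme and on the $K$-theory class of the virtual tangent bundle.
In particular, suppose that $F$ is the zero scheme of a section of a vector bundle $\mathcal{V}$ on a
smooth projective variety $Y$, and that its virtual tangent bundle has class $T_{Y} - \mathcal{V}$.
Then $[F]^{\vir}$ pushes forward to the top Chern class of $\mathcal{V}$.

\section{Segre classes on Hilbert schemes of points}
\label{sec: Segre}

Let $Y$ be any smooth projective surface, possibly disconnected, and $\Lambda$ a line bundle on it.
Let $\mathcal{Z} \subset Y^{[n]} \times Y$ be the universal subscheme, $\Lambda^{[n]}$ the
tautological bundle of rank $n$, and $s = 1 / c$ the total Segre class.
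Until the end of the proof of Prop.\ \ref{prop: gamma}, the integers $n \ge m \ge 0$ are arbitrary
and $j = n - m$. Put
\[
 \Gamma_{n, l} = \pr_{\ast} \bigl( s_{2n - l}(\Lambda^{[n]}) \cdot
 \mathcal{Z}^{(1)} \cdots \mathcal{Z}^{(l)} \bigr) \in \CH_{l}(Y^{l}),
\]
where $\mathcal{Z}^{(u)} \subset Y^{[n]} \times Y^{l}$ is the pullback of $\mathcal{Z}$ by the
$u$-th projection.

A \emph{standard cycle} on $Y^{l}$ is obtained by partitioning $\{1, \dots, l\}$ into blocks $B$,
pushing a monomial in $\Lambda$, $K_{Y}$, $c_{2}(Y)$ forward along the diagonal $Y \to Y^{B}$ for
each block, and taking the product.
The recursion of Ellingsrud, G\"ottsche and Lehn \cite[\S\S 1--3]{EGL01} writes $\Gamma_{n, l}$ as the
pushforward from $Y^{n} \times Y^{l}$ of a universal polynomial in diagonals and in pullbacks of
$\Lambda$, $K_{Y}$, $c_{2}(Y)$. Its steps are identities of Chern classes on the nested Hilbert scheme
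$Y^{[n - 1, n]}$, which is the projectivization of the universal ideal on $Y^{[n - 1]} \times Y$
and has the expected dimension (see \cite{EL99}). They hold in Chow groups and do not depend on $k$.
Therefore $\Gamma_{n, l}$ is a linear combination of standard cycles, whose coefficients are
polynomials in $\Lambda^{2}$, $\Lambda K_{Y}$, $K_{Y}^{2}$, $\chi(\Order_{Y})$ independent of
$(k, Y, \Lambda)$.

We average this expression over the symmetric group. For $l = 2m$, all products of $m$ diagonals
attached to partitions into pairs then have the same coefficient, which we call $\gamma_{n, m}$.

\begin{Prop} \label{prop: gamma}
Put $d = 1 - 6w + 6w^{2}$. Then $\gamma_{n, m}$ is the coefficient of $w^{j}$ in
\[
 (1 - w)^{\Lambda K_{Y} - 2 K_{Y}^{2} - j - 1} \,
 (1 - 2w)^{(\Lambda - K_{Y})^{2} + 3 \chi(\Order_{Y}) - 2n - 2j - 1} \,
 d^{\, n + 2j - 1 - \chi(\Lambda)}.
\]
\end{Prop}

\begin{proof}
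Both sides are universal polynomials, so we may take $k = \C$.
Lehn's formula \cite{Leh99}, proved in \cite{Voi19} and \cite{MOP19}, states that
\[
 \Sigma(z) := \sum_{n} z^{n} \int_{Y^{[n]}} s_{2n}(\Lambda^{[n]})
 = \frac{(1 - w)^{\Lambda K_{Y} - 2 K_{Y}^{2}}
 (1 - 2w)^{(\Lambda - K_{Y})^{2} + 3 \chi(\Order_{Y})}}{d^{\, \chi(\Lambda)}},
\]
where $z = w (1 - w)(1 - 2w)^{4} d^{-3}$.

Let $\delta \in H^{2}(Y, \Q)$ be orthogonal to $\Lambda$ and $K_{Y}$, and let
$\mu(\delta) \in H^{2}(Y^{[n]}, \Q)$ be its image under $\mathcal{Z}$.
A standard cycle pairs to zero with $\delta^{\otimes l}$ unless every block is a pair carrying
the monomial $1$. Hence
\[
 G := \sum_{n} z^{n} \int_{Y^{[n]}} s(\Lambda^{[n]}) \exp \mu(\delta)
 = \sum_{n, m} \gamma_{n, m} z^{n} \frac{(\delta^{2} / 2)^{m}}{m!}.
\]
The series $G$ is multiplicative for disjoint unions. The five numbers
$\Lambda^{2}$, $\Lambda K_{Y}$, $K_{Y}^{2}$, $\chi(\Order_{Y})$, $\delta^{2}$ are additive, and their
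values span $\Q^{5}$ (use $\mathbb{P}^{2}$ and $\mathbb{P}^{1} \times \mathbb{P}^{1}$).
So $\log G$ is linear in them. Thus $G = \Sigma(z) \exp(\delta^{2} Q(z) / 2)$ for a universal series
$Q$, and $\gamma_{n, m}$ is the coefficient of $z^{n}$ in $\Sigma Q^{m}$.

Put $Q_{0} = w (1 - w)(1 - 2w)^{2} d^{-2}$; this series appears in \cite{GK22}.
The derivative of $z$ with respect to $w$ is $(1 - 2w)^{3} d^{-4}$. Changing variables in the residue
of $\Sigma Q_{0}^{m} z^{-n - 1}$ shows that the coefficient of $z^{n}$ in $\Sigma Q_{0}^{m}$ is the
number in the proposition. It remains to prove $Q = Q_{0}$.

We have $\gamma_{1, 1} = 1$. On the blow-up of $Y^{2}$ along the diagonal, with exceptional divisor
$\Xi$, the bundle $\Lambda^{[2]}$ has Chern roots $\Lambda_{1}$ and $\Lambda_{2} - \Xi$. So
\[
 \gamma_{2, 1} \delta^{2} = \frac{1}{2} \int_{Y^{2}}
 (\Lambda_{1}^{2} + \Lambda_{1} \Lambda_{2} + \Lambda_{2}^{2} - \Delta_{Y})(\delta_{1} + \delta_{2})^{2}
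 = (\Lambda^{2} - 2) \delta^{2}.
\]
As $\Sigma = 1 + \Lambda^{2} z + \cdots$, we get $Q \equiv z - 2z^{2} \equiv Q_{0} \bmod z^{3}$.

For $n \ge 3$ we follow Voisin's method. Take a K3 surface $Y$ whose Picard group is generated by an
ample $\Lambda$ with $\Lambda^{2} = 4n - 4$. Then $\Lambda$ is $(n - 1)$-very ample
(\cite[Thm.\ 1.1]{Knu01}; see also \cite{Voi19}). So $\Lambda^{[n]}$ is the quotient of a trivial bundle
of rank $h^{0}(\Lambda) = 2n$ by a subbundle of rank $n$, and $s_{2n - 2}(\Lambda^{[n]}) = 0$.
Hence the coefficient of $z^{n}$ in $\Sigma Q$ vanishes. That of $\Sigma Q_{0}$ is, with $y = w(1 - w)$,
the coefficient of $y^{n - 1}$ in $(1 - 4y)(1 - 6y)^{n - 3}$, which also vanishes.
Induction on $n$ gives $Q = Q_{0}$.
\end{proof}

We return to $X$ and the integers \eqref{eq: numbers}.
Let $V$ be a proper algebraic space and $c$ an operational class of degree two on $V \times X$.
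With $c^{(u)}$ its $u$-th pullback to $V \times X^{2m}$, define
\[
 \Phi_{c}(\alpha) = (\pi^{\times 2m})_{\ast} \pr_{\ast}
 \bigl( c^{(1)} \cdots c^{(2m)} \cap (\alpha \times [X^{2m}]) \bigr).
\]
The map $\Phi_{c} \colon \CH_{\ast}(V) \to \CH_{\ast}(X^{2m})$ preserves dimension.
If $c$ is pulled back along a proper map $V \to V'$, then $\Phi_{c}$ factors through
$\CH_{\ast}(V')$, by the projection formula.
Write $c \sim c'$ if $c - c'$ is a sum of exterior products of a class on $V$ with a class of
codimension at most one on $X$. Since $\pi$ kills such classes on $X$,
\begin{equation} \label{eq: negligible}
 c \sim c' \quad \Longrightarrow \quad \Phi_{c} = \Phi_{c'}.
\end{equation}
All this also holds $\Gm$-equivariantly, with trivial action on $X$ and with values in
$\CH_{\ast}(X^{2m})[t]$.

\begin{Prop} \label{prop: two values} \mbox{}
\begin{enumerate}
\item For $\Lambda = K_{X} + L$, we have $\Phi_{\mathcal{Z}}(s_{2j}(\Lambda^{[n]})) = \Pi_{m}$.
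\item For any $\theta \in \CH^{2}(X)$, we have $\Phi_{\mathcal{Z} + \theta}([X^{[m]}]) = \Pi_{m}$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Consider a standard cycle of dimension $2m$ on $X^{2m}$ not killed by $\pi^{\times 2m}$.
Its blocks of size one have dimension zero, and the other blocks have dimension at most two.
The sizes and the dimensions both add up to $2m$, so all blocks are pairs carrying the monomial $1$.
As $(\pi \times \pi)_{\ast} \Delta_{X} = \pi$, the left-hand side is $\gamma_{n, m} \Pi_{m}$.
By Prop.\ \ref{prop: gamma}, \eqref{eq: numbers} and \eqref{eq: RR}, the number $\gamma_{n, m}$ is the
coefficient of $w^{j}$ in $f(w) / (1 - w)$, where
\[
 f(w) = (1 - 2w)^{(a - 2) \kappa - 4} (1 - 6w + 6w^{2}).
\]
This is a polynomial of degree less than $j$. Hence $\gamma_{n, m} = f(1) = 1$, because $a$ is even.

(2) Resolve the rational map $X^{m} \dashrightarrow X^{[m]}$, which has degree $m!$.
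Then $\mathcal{Z}$ pulls back to the sum of the graphs of the $m$ projections.
Expand the product of the $2m$ factors. A term in which one of the graphs is absent pushes forward to
zero, and a term in which one of them occurs exactly once is killed by $\pi$.
In the remaining terms every graph occurs twice and $\theta$ does not occur.
Each partition into pairs arises $m!$ times.
\end{proof}

\section{Moduli of pairs}
\label{sec: pairs}

A \emph{pair} $(E, s)$ consists of a torsion-free sheaf $E$ on $X$ of rank two, with
$\det E \cong L$ and $\deg c_{2}(E) = n$, and a non-zero section $s$.
Let $E_{s} \subset E$ be the saturation of $\Order_{X} s$.
The Picard scheme of $X$ is \'etale, so the condition on the determinant is open and closed.
For a family $\E$ we have $\det \E = L \boxtimes \lambda$ with a line bundle $\lambda$ on the base.

Pairs form an open substack of the derived linear stack $R\Gamma(X, \E)$ over the derived moduli stack
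of sheaves \cite{TV07}. Its tangent complex $T$ lies in a triangle
\begin{equation} \label{eq: tangent}
 R\Hom(\E, \E) \xrightarrow{\ s\ } R\Gamma(X, \E) \to T.
\end{equation}
The map $\Ext^{2}(E, E) \to H^{2}(X, E)$ is surjective, since it is dual to the injection
$\Hom(E, K_{X}) \to \Hom(E, E \otimes K_{X})$ given by $s$.
So this stack is quasi-smooth, of virtual dimension $2m + 1$ by \eqref{eq: RR}.

Write $P(G)$ for the Hilbert polynomial of a sheaf $G$ with respect to $H$, and put $P = P(E)$.
Polynomials are ordered by their values at large arguments. For an effective class $D \in \Pic(X)$
and $n_{1}, n_{2} \ge 0$ with $n_{1} + n_{2} = n - D(L - D)$, consider the projective scheme
\[
 W = \{ (C, Z_{1}, Z_{2}) \in |D| \times X^{[n_{1}]} \times X^{[n_{2}]} \mid Z_{1} \subset C \}.
\]
It parametrizes the split pairs $(E_{1}, s) \oplus E_{2}$, where $E_{1} = I_{Z_{1}}(D)$,
$E_{2} = I_{Z_{2}}(L - D)$ and $s$ is an equation of $C$.
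We call $W$ a \emph{wall} if it is non-empty and $P(E_{2}) > P / 2$, and we call $P(E_{2})$ its
\emph{level}. On a wall we have
\begin{equation} \label{eq: wall inequality}
 (L - 2D) H \ge 0.
\end{equation}
So $D$ has bounded degree, and there are finitely many walls.
Let $\tau_{1} > \dots > \tau_{g}$ be their levels.

Let $\mathfrak{N}_{i}$ be the stack of pairs such that
\[
 P(E / E_{s}) \ge \tau_{i}, \qquad
 P(G) \le \tau_{i} \ \text{ for all subsheaves } G \subset E \text{ of rank one}.
\]
Let $M_{i} \subset \mathfrak{N}_{i}$ be the locus where the second inequality is always strict, and put
$M_{0} = \emptyset$. These conditions are open, by Grothendieck's boundedness lemma and the properness
of Quot schemes.

If $P(E / E_{s}) > P / 2$ and $G \subset E$ is saturated of rank one with $P(G) > P / 2$, then
$G \ne E_{s}$, and the split pair $(E / G, s) \oplus G$ shows that $P(G)$ is a level.
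This has two consequences. First, $M_{i - 1}$ is the locus in $\mathfrak{N}_{i}$ where
$P(E / E_{s}) > \tau_{i}$. Second, as $\chi(E)$ is odd, the sheaf of every pair in $M_{g}$ is
Gieseker stable.

Let $E_{1}, E_{2}$ be torsion-free of rank one with $P(E_{2}) = \tau_{i}$.
Pairs of the following two forms lie in $\mathfrak{N}_{i}$:
\begin{align}
 & 0 \to E_{1} \to E \to E_{2} \to 0, && s \in H^{0}(X, E_{1}); \label{eq: first form} \\
 & 0 \to E_{2} \to E \to E_{1} \to 0, && s \notin H^{0}(X, E_{2}). \label{eq: second form}
\end{align}
Indeed, a subsheaf of rank one embeds in $E_{1}$ or in $E_{2}$, and $E_{2}$ embeds in $E / E_{s}$.
The pairs of the form \eqref{eq: first form} make up the complement of $M_{i - 1}$, and those of the form
\eqref{eq: second form} the complement of $M_{i}$.

Consider the $\mathbb{P}^{1}$-bundle over $\mathfrak{N}_{i}$ whose points are triples $(E, s, \sigma)$ with
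$\sigma \in \lambda \cup \{\infty\}$. Let $\MM_{i}$ be the open substack where $\sigma = 0$ is allowed only
over $M_{i - 1}$ and $\sigma = \infty$ only over $M_{i}$. This is the master space of the $i$-th level.

\begin{Prop} \label{prop: proper}
The stacks $\MM_{i}$ and $M_{i}$ are proper algebraic spaces.
\end{Prop}

\begin{proof}
We use induction on $i$ and elementary modifications as in Langton \cite{Lan75}.
Since $M_{i}$ is closed in $\MM_{i}$, it suffices to treat $\MM_{i}$, assuming $M_{i - 1}$ proper.
Pairs of the form \eqref{eq: first form} are bounded, so $\MM_{i}$ is of finite type.

We begin with an observation. Let $(E, s)$ and $(E', s')$ lie in $\mathfrak{N}_{i}$, and let
$\varphi \colon E \to E'$ be non-zero with $\varphi(s) = 0$. Then $\varphi$ embeds $E / E_{s}$ in $E'$, so
$P(E / E_{s}) = \tau_{i}$. Since $P(E'_{s'}) < \tau_{i}$, we obtain
\begin{equation} \label{eq: observation}
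 (E, s) \notin M_{i - 1}, \qquad (E', s') \notin M_{i}, \qquad \varphi(E) \cap E'_{s'} = 0.
\end{equation}

The automorphism group scheme of $(E, s)$ is open in the affine space $1 + \Hom(E / E_{s}, E)$.
By \eqref{eq: observation}, a non-zero element of $\Hom(E / E_{s}, E)$ splits the pair.
So this group is trivial unless the pair lies on a wall of level $\tau_{i}$, in which case it is the $\Gm$
that scales $E_{2}$. In that case $\sigma \ne 0, \infty$, and $\Gm$ acts on $\lambda$ with weight one.
Thus $\MM_{i}$ has trivial stabilizers and is an algebraic space.

Let $R$ be a discrete valuation ring over $k$ with uniformizer $\varpi$ and algebraically closed residue
field, and let $(E, s, \sigma)$ be a point of $\MM_{i}$ over its fraction field.
A \emph{model} is an extension $\E$ of $(E, s)$ to an $R$-point of $\mathfrak{N}_{i}$.
Denote its special fiber by $E_{0}$, and let $v(\E) \in \Z \cup \{\pm \infty\}$ be the valuation of $\sigma$
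with respect to the lattice $\lambda(\E)$. The model gives an $R$-point of $\MM_{i}$ if and only if
\begin{equation} \label{eq: admissible}
 v(\E) > 0 \Rightarrow (E_{0}, s) \in M_{i - 1}, \qquad
 v(\E) < 0 \Rightarrow (E_{0}, s) \in M_{i}.
\end{equation}

For separatedness, suppose that $\E \not\subset \E'$ are models that both satisfy \eqref{eq: admissible}.
Let $b > 0$ be minimal with $\varpi^{b} \E \subset \E'$. The reduction of $\varpi^{b}$ is a non-zero map
$E_{0} \to E'_{0}$ killing $s$, so \eqref{eq: observation} applies. It gives $v(\E) \le 0 \le v(\E')$.
It also shows that if $(s, x)$ is a basis of $\E$ at the generic point of the special fiber, then
$(s, \varpi^{b} x)$ is a basis of $\E'$ there. Hence $\lambda(\E') = \varpi^{b} \lambda(\E)$ and
$v(\E') = v(\E) - b$, a contradiction.

For properness we may enlarge $R$, and we may assume $\sigma \ne 0, \infty$, as this locus is open and dense.
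A model exists. If $(E, s) \in M_{i - 1}$, this follows from the induction hypothesis.
Otherwise the pair has the form \eqref{eq: first form}. Then $(E_{1}, s)$ and $E_{2}$ extend over $R$ because
walls are projective, and the extension class extends after multiplication by a power of $\varpi$.

Suppose that a model $\E$ violates \eqref{eq: admissible}.
If $v(\E) > 0$, replace $\E$ by the kernel of $\E \to E_{0} / (E_{0})_{s}$.
The new special fiber has the form \eqref{eq: second form}, and $v$ decreases by one.
If $v(\E) < 0$, choose $G \subset E_{0}$ of rank one with $P(G) = \tau_{i}$, and replace $\E$ by
$\varpi^{-1} \ker(\E \to E_{0} / G)$.
The new special fiber has the form \eqref{eq: first form}, and $v$ increases by one.
After finitely many steps \eqref{eq: admissible} holds, at the latest when $v = 0$.
\end{proof}

Let $\mathcal{M}$ be the moduli scheme of Gieseker stable sheaves of rank two with determinant $L$ and
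$\deg c_{2} = n$. As $\chi(E)$ is odd, it is projective and carries a universal sheaf
(\cite{Gie77}, \cite{Mar78}). We have a forgetful map $M_{g} \to \mathcal{M}$.

\begin{Prop} \label{prop: dimension}
If $a$ is large enough, then $\dim \mathcal{M} < 2m$.
\end{Prop}

\begin{proof}
For stable $E$, \eqref{eq: RR} and Serre duality give
\[
 \dim \Ext^{1}(E, E) = 2m + 3 - (a - 2) \kappa + \dim \Hom(E, E \otimes K_{X}).
\]
So it suffices to bound the last term independently of $a$ and $E$.
Choose $h^{0}(2 K_{X})$ points at which $E$ is locally free, such that no non-zero section of $2 K_{X}$ vanishes
at all of them. The maps $E \to E \otimes K_{X}$ vanishing at these points form a subspace $U$ of codimension at
most $4 h^{0}(2 K_{X})$. They have determinant zero, and trace zero because $h^{0}(K_{X}) = 0$.
Thus they have square zero at the generic point, and so any two of them anticommute.
It follows that the non-zero elements of $U$ have the same kernel $G$, and that they factor through maps
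$E / G \to G \otimes K_{X}$. If $U \ne 0$, then
\[
 \dim U \le h^{0}(K_{X} + 2 c_{1}(G) - L).
\]
By stability this line bundle has degree at most $K_{X} H$.
Effective divisors of bounded degree form a bounded family, which gives the required bound.
\end{proof}

From now on $a$ is as in this proposition.

\section{Wall-crossing and the diagonal}
\label{sec: diagonal}

Let $\Gm$ act on $\MM_{i}$ by scaling $\sigma$. The universal sheaf $\E$ and the class $h = c_{1}(\lambda)$ are
pulled back from $\mathfrak{N}_{i}$, and so are equivariant.
The space $\MM_{i}$ is quasi-smooth of virtual dimension $2m + 2$.
The divisors $M_{i - 1} = \{\sigma = 0\}$ and $M_{i} = \{\sigma = \infty\}$ are fixed. Their virtual classes are
those defined by \eqref{eq: tangent}, and their normal bundles have Euler classes $h + t$ and $-h - t$.

A family of fixed points with $\sigma \ne 0, \infty$ is a family of pairs with a $\Gm$-action that fixes $s$ and
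compensates the scaling of $\sigma$. Its weight decomposition is a splitting $\E_{1} \oplus \E_{2}$, and $\sigma$
removes the scalar automorphisms of $\E_{2}$.
So the rest of the fixed scheme is the disjoint union of the walls $W$ of level $\tau_{i}$.
On $W$ we have $h = -t$ and
\[
 \E_{1} = I_{\mathcal{Z}_{1}}(D) \otimes \Order(1), \qquad
 \E_{2} = I_{\mathcal{Z}_{2}}(L - D) \otimes \Order(-1) \otimes \lambda,
\]
where $\Order(1)$ comes from $|D|$. In particular,
\begin{equation} \label{eq: c2 on wall}
 c_{2}(\E) \sim \mathcal{Z}_{1} + \mathcal{Z}_{2} + D \cdot (L - D).
\end{equation}
The right-hand side does not involve $t$ and comes from $X^{[n_{1}]} \times X^{[n_{2}]} \times X$.

By \eqref{eq: tangent}, the virtual normal bundle of $W$ has class
\begin{equation} \label{eq: normal}
 N_{W} = R\Gamma(X, \E_{2}) - R\Hom(\E_{1}, \E_{2}) - R\Hom(\E_{2}, \E_{1}),
\end{equation}
where the three terms have weights $h$, $h$ and $-h$. The fixed part has class
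\begin{align*}
 & R\Gamma(X, \E_{1}) - R\Hom(\E_{1}, \E_{1}) - R\Hom(\E_{2}, \E_{2}) + \Order \\
 & \quad = T_{|D| \times X^{[n_{1}]} \times X^{[n_{2}]}}
 - \Order(D)^{[n_{1}]} \otimes \Order(1) - H^{1}(X, D) \otimes \Order(1).
\end{align*}
Here we used $H^{2}(X, D) = 0$, which holds because $D$ is effective and $h^{0}(K_{X}) = 0$.
The scheme $W$ is the zero scheme of the tautological section of $\Order(D)^{[n_{1}]} \otimes \Order(1)$.
Adding the zero section of $H^{1}(X, D) \otimes \Order(1)$ and applying Siebert's formula, we find that
$[W]^{\vir}$ pushes forward to
\begin{equation} \label{eq: wall class}
 c_{1}(\Order(1))^{h^{1}(D)} \cdot c_{n_{1}} \bigl( \Order(D)^{[n_{1}]} \otimes \Order(1) \bigr)
\end{equation}
on $|D| \times X^{[n_{1}]} \times X^{[n_{2}]}$. The class \eqref{eq: normal} is restricted from this product.

Let $\alpha_{W} \in \CH_{2m}(W)$ be the coefficient of $h^{-2}$ in $[W]^{\vir} / \eu(N_{W})$.
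We write $\Phi$ for $\Phi_{c_{2}(\E)}$.

\begin{Prop} \label{prop: sum}
We have $\sum_{W} \Phi(\alpha_{W}) = 0$, where $W$ runs through all walls.
\end{Prop}

\begin{proof}
By Prop.\ \ref{prop: proper}, the class $\Phi(h \cap [\MM_{i}]^{\vir})$ is defined and is a polynomial in $t$.
Compute it by \eqref{eq: localization} and take the coefficient of $t^{-1}$.
In view of \eqref{eq: negligible} and \eqref{eq: c2 on wall}, this gives
\[
 \Phi(h \cap [M_{i - 1}]^{\vir}) - \Phi(h \cap [M_{i}]^{\vir})
 = \sum_{W \text{ of level } \tau_{i}} \Phi(\alpha_{W}).
\]
Summing over $i$, we are reduced to showing $\Phi(h \cap [M_{g}]^{\vir}) = 0$.
On $M_{g} \times X$, the sheaf $\E$ is the pullback of a universal sheaf $\mathcal{U}$ on $\mathcal{M} \times X$,
twisted by a line bundle from $M_{g}$. So $c_{2}(\E) \sim c_{2}(\mathcal{U})$, and $\Phi$ factors through
$\CH_{\ast}(\mathcal{M})$. But $h \cap [M_{g}]^{\vir}$ has dimension $2m$, and $\CH_{2m}(\mathcal{M}) = 0$ by
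Prop.\ \ref{prop: dimension}.
\end{proof}

\begin{Prop} \label{prop: few walls}
If $\Phi(\alpha_{W}) \ne 0$, then $D = 0$ or $D$ is numerically equivalent to $K_{X}$.
\end{Prop}

\begin{proof}
By \eqref{eq: wall class} we must have $h^{1}(D) \le \dim |D|$, that is, $\chi(D) \ge 1$.
By \eqref{eq: c2 on wall} the image of $\alpha_{W}$ in $\CH_{2m}(X^{[n_{1}]} \times X^{[n_{2}]})$ must be non-zero,
so $n_{1} + n_{2} \ge m$. These two conditions read
\[
 D^{2} \ge D K_{X}, \qquad D(L - D) \le (a - 1) \kappa.
\]
Put $x = D K_{X} / \kappa \ge 0$. By the Hodge index theorem $D^{2} \le x^{2} \kappa$, with equality only if $D$ is
numerically equivalent to $x K_{X}$. Hence $x \le x^{2}$ and $x(a - x) \le a - 1$, which leaves
$x = 0$, $x = 1$ and $x \ge a - 1$.
In the first two cases $D^{2} = x^{2} \kappa$, and we are done because $D$ is effective.
In the third case $(L - 2D) K_{X} < 0$, while
\[
 (L - 2D)^{2} = L^{2} - 4 D(L - D) \ge (a - 2)^{2} \kappa > 0.
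\]
Since $K_{X}$ and $H$ lie in the positive cone, this gives $(L - 2D) H < 0$, contrary to
\eqref{eq: wall inequality}.
\end{proof}

\begin{Prop} \label{prop: diagonal}
We have $\pi = 0$.
\end{Prop}

\begin{proof}
For $D = 0$ there is exactly one wall, namely $W = X^{[n]}$, with $\E_{1} = \Order_{X}$.
The first two terms of \eqref{eq: normal} cancel. Put $\Lambda = K_{X} + L$. By Serre duality,
$R\Hom(\E_{2}, \Order_{X})$ is dual in $K$-theory to $(\chi(\Lambda) \cdot \Order - \Lambda^{[n]}) \otimes \lambda$.
Therefore
\[
 \frac{1}{\eu(N_{W})} = (-h)^{\chi(\Lambda) - n} \sum_{l} s_{l}(\Lambda^{[n]}) h^{-l}.
\]
As $\chi(\Lambda) - n = 2j - 2$, we get $\alpha_{W} = s_{2j}(\Lambda^{[n]})$.
So $\Phi(\alpha_{W}) = \Pi_{m}$ by Prop.\ \ref{prop: two values} (1).

Now let $D$ be an effective class numerically equivalent to $K_{X}$.
Then $n_{1} + n_{2} = m$ and $\chi(D) = 1$, so $[W]^{\vir}$ has dimension $n_{1} + 2 n_{2}$.
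This is less than $2m$, and so $\alpha_{W} = 0$, unless $n_{1} = 0$.
If $n_{1} = 0$, then $\alpha_{W}$ is the leading coefficient of $[W]^{\vir} / \eu(N_{W})$, namely
$(-1)^{\chi(E_{2}, E_{1})} [W]^{\vir}$. The exponent
\[
 \chi(E_{2}, E_{1}) = \chi(2 K_{X} - L) - m = (a - 2) \kappa - 2
\]
is even. By \eqref{eq: wall class}, the class $[W]^{\vir}$ pushes forward to $[X^{[m]}]$.
So $\Phi(\alpha_{W}) = \Pi_{m}$ by Prop.\ \ref{prop: two values} (2).

Let $\nu \ge 0$ be the number of effective classes numerically equivalent to $K_{X}$.
Prop.\ \ref{prop: sum} and \ref{prop: few walls} give $(1 + \nu) \Pi_{m} = 0$, hence $\Pi_{m} = 0$.

Finally, for $l \ge 2$, restrict $\Pi_{l}$ to the diagonal of the last two factors and push it forward to
$X^{2l - 2}$. The partitions containing $\{2l - 1, 2l\}$ contribute $(b_{2} - \rho) \Pi_{l - 1}$.
The others contribute $(2l - 2) \Pi_{l - 1}$, since $\pi$ is a symmetric idempotent.
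The factor $b_{2} - \rho + 2l - 2$ is positive, so $\Pi_{l} = 0$ implies $\Pi_{l - 1} = 0$.
Thus $\pi = \Pi_{1} = 0$.
\end{proof}

\section{Finite generation and special values}

\begin{proof}[Proof of Thm.\ \ref{thm: surfaces}]
The number $b_{2} - \rho$ is a birational invariant and vanishes for ruled surfaces.
So we may assume that $K_{X}$ is nef. Since $H^{2}(X, \Order_{X}) = 0$, the Picard scheme is smooth and
$b_{1} = 2 h^{1}(\Order_{X})$. Noether's formula becomes
\[
 b_{2} = 10 - 8 h^{1}(\Order_{X}) - K_{X}^{2},
\]
so $h^{1}(\Order_{X}) \le 1$. If $h^{1}(\Order_{X}) = 1$, then an ample class and a fiber of the Albanese map give
$\rho \ge 2$. Hence $\rho = b_{2} = 2$ and $K_{X}^{2} = 0$.

If $h^{1}(\Order_{X}) = 0$ and $K_{X}^{2} = 0$, then $X$ is an Enriques surface or has Kodaira dimension one.
In both cases it has an elliptic or quasi-elliptic fibration over $\mathbb{P}^{1}$ \cite{BM76}.
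The associated Jacobian surface has the same Betti numbers and Picard number
(\cite[Chap.\ V, \S 3]{CD89}; see also \cite[Thm.\ 6.6]{LLR04}).
It therefore has $\chi(\Order) = 1$, and it is rational by the canonical bundle formula. So $\rho = b_{2}$.

In the remaining case $h^{1}(\Order_{X}) = 0$ and $K_{X}^{2} > 0$. This is the only case in which $X$ is of general
type. Prop.\ \ref{prop: diagonal} gives (2), and $b_{2} - \rho = \deg(\pi \cdot \Delta_{X}) = 0$.
\end{proof}

\begin{proof}[Proof of Thm.\ \ref{thm: main}]
Let $f \colon X \to S$ be a regular proper model of the curve. It has a section, so
$\Pic_{X / S}^{0}$ is the identity component of $\mathcal{A}$ and
$\Lie(\mathcal{A}) \cong R^{1} f_{\ast} \Order_{X}$ (\cite[9.5/4, 8.4/1]{BLR90}).
The Leray spectral sequence gives
\[
 H^{2}(X, \Order_{X}) \cong H^{1}(S, \Lie(\mathcal{A})) = 0.
\]
Let $l$ be a prime not dividing $q$. By Thm.\ \ref{thm: surfaces} (1), the group
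$H^{2}(X_{\overline{\F}_{q}}, \Q_{l}(1))$ is spanned by divisors.
Taking Galois invariants, we get the Tate conjecture for $X$. Hence the $l$-primary part of $\Br(X)$ is finite
(\cite[Thm.\ 5.2]{Tat68}). Since $f$ has a section, $\Br(X) \cong \Sha(A)$ (\cite[\S 4]{Gro68}).

Now let $A$ become an isogeny factor of a product $J$ of such Jacobians over $K'$.
Then there is a map $\Sha(A) \to \Sha(J / K')$ whose kernel is killed by a positive integer.
So the $l$-primary part of $\Sha(A)$ has finite exponent. It is finite, because the $l$-torsion of $\Sha(A)$
is finite.

In both cases $\Sha(A)$ is finite by \cite[Chap.\ I, Thm.]{KT03}.
The remaining assertions are then the conclusions of \cite[Thm.\ 1.1]{GS20}.
\end{proof}

\begin{proof}[Proof of Thm.\ \ref{thm: weights}]
The relation in Thm.\ \ref{thm: surfaces} (2) holds over a finite extension of $\F_{q}$.
So the rational Chow motive of $X$ is a direct summand of a sum of Tate twists of Artin motives.
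In particular $X$ is of abelian type and satisfies the Tate conjecture.
For such varieties, Kahn \cite{Kah03} proved that
\[
 H_{W}^{i}(X, \Z(n)) \otimes \Z_{l} \cong H_{\mathrm{cont}}^{i}(X, \Z_{l}(n))
\]
for all $i$, $n$ and all primes $l$; see \cite[\S 1]{Gei04}.
By \cite[Thm.\ 1.2, 1.3]{Gei04}, these isomorphisms imply finite generation and the special value formula.
\end{proof}

\end{document}
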